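\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\numberwithin{equation}{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\gotha}{\mathfrak{a}}
\newcommand{\gothp}{\mathfrak{p}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\divi}{div}
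\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\LC}{LC}

\begin{document}

\title{Log canonical models for linear differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a linear differential operator of any order, on a complex
algebraic variety of any dimension, acquires log canonical singularities
after finitely many blowups. The resulting variety is $\QQ$-factorial and
klt, and nothing is changed over the locus where the operator was already
log canonical. This is a counterpart, for partial differential equations
with infinite-dimensional solution spaces, of the resolution of turning
points of flat connections by Kedlaya and Mochizuki. The proof compares the
norm of the operator at a valuation with the log discrepancy of the
valuation. We show that the optimal ratio is attained by a divisor which
can be extracted by itself, and that these ratios satisfy the ascending
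chain condition.
\end{abstract}

\section*{Introduction}

The asymptotic solutions of the equation $\hbar^2 y'' = q(x)y$ break down
at the zeroes of $q$, its \emph{turning points}. At a simple zero, the
classical remedy is to rescale $x$ by $\hbar^{2/3}$, which amounts to a
weighted blowup of the $(x,\hbar)$-plane. For flat meromorphic connections,
blowing up removes turning points in general. This was conjectured by
Sabbah for surfaces, and proved by Kedlaya \cite{ked1, ked3} and Mochizuki
\cite{mochizuki} in all dimensions. Kedlaya's method is to study norms of
differential operators as functions on a space of valuations, and to show
that these functions are controlled by a single birational model.

A flat connection has a finite-dimensional space of solutions, whereas a
single linear partial differential equation does not. For the latter, much
less is known. Operators of order one include vector fields, whose
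singularities were reduced by Seidenberg \cite{seidenberg} in dimension two
and by Panazzolo and McQuillan \cite{panazzolo3, mp} in dimension three;
see \cite{cs} for a recent survey. Operators of higher order have been
treated by Panazzolo \cite{panazzolo2} in dimension two. Here we prove a
reduction theorem with no restriction on the order or on the dimension. We
first describe the statement, then the proof, and then what is left open.

\subsection{Log canonical operators}

Let $P$ be a nonzero linear differential operator with rational
coefficients on a variety $X$. For a valuation $v$ of the function field,
put
\[
v(P) = \inf_{f \neq 0} \bigl( v(Pf) - v(f) \bigr),
\]
so that $e^{-v(P)}$ is the operator norm used in \cite[\S 1.4]{ked1}.
Choose a divisor $L$ such that $P$ carries $\calO_X$ into $\calO_X(L)$, and
put $\phi(v) = v(P) + v(L)$. We say that $P$ is \emph{log canonical} if
$\phi(v) \leq 0$ for every divisorial valuation $v$ centered on $X$. In
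words, no blowup makes the operator divisible by the equation of the
exceptional divisor, as a logarithmic operator.

For $\hbar^2\del_x^2 - q(x)$, this condition fails exactly at the turning
points. For a vector field, it says that the linear part at each zero is
not nilpotent. In general, it implies that at a smooth point the operator
is \emph{elementary}: there are no formal coordinates and weights for which
all of its monomials have positive degree.

Our main result (Theorem~\ref{T:main}) is the following. \emph{For any
finite family of such operators on a smooth quasi-projective complex
variety $X$, there is a projective birational morphism $Y \to X$, with $Y$
$\QQ$-factorial and klt, on which the family becomes log canonical. The
morphism is an isomorphism over the log canonical locus.}

\subsection{Thresholds}

Write $A$ for the log discrepancy, and call $c = \inf\{A(v)/\phi(v):
\phi(v) > 0\}$ the \emph{threshold} of $P$. We construct $Y$ by repeatedly
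extracting a divisor which computes the threshold. Two things must be
proved.

The first (\S~\ref{sec:extract}) is that such a divisor exists and can be
extracted alone. One cannot argue as for an ideal, because there is no log
resolution of $P$ to start from. Instead, we show that an optimal valuation
computes the log canonical threshold of its own valuation ideals. These
ideals are not known to form a finitely generated algebra, and
approximating them introduces an error. We remove it by passing to high
powers of $P$, as in the computation of a spectral radius. The geometric
input is the theorem of Campana and P\u{a}un \cite{cp} on orbifold
cotangent bundles.

The second (\S~\ref{sec:acc}) is that thresholds of operators of bounded
order in bounded dimension satisfy the ascending chain condition. This
forces the process to stop. The proof rests on Birkar's boundedness
theorems \cite{birkar1, birkar2}.

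\subsection{Further remarks}

The variety $Y$ may be singular. In dimension two it has quotient
singularities, and for a vector field in any dimension it can be replaced
by a smooth orbifold (Corollary~\ref{C:vector fields}). We do not prove
that this is possible for higher order in general, nor do we obtain a
formal normal form comparable to a good decomposition. We work only in the
algebraic category.

Several ideas are borrowed. The threshold is modeled on the interpolation
between the canonical classes of a variety and of a foliation
\cite{ps, ss}, for which an ascending chain condition was proposed by
McKernan. The approximation of valuations by plt blowups follows Li and Xu
\cite{lx, xu}. The induction in \S~\ref{sec:acc} follows the pattern used
for ordinary log canonical thresholds in \cite{mckp, hmx}.

\section{Differential operators and valuations}

We first fix terminology, and record how the norm of an operator depends on
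the valuation.

\setcounter{theorem}{0}
\begin{convention}
Varieties are normal and quasi-projective over $\CC$. Valuations are real
and trivial on $\CC$. We identify a prime divisor $E$ over $X$ with its
valuation, writing $E(f)$ and $E(D)$ for orders of vanishing. We use the
language of \cite{kollar}. The log discrepancy of a pair $(X,B)$ is denoted
$A_{X,B}$, or simply $A$.
\end{convention}

\subsection{Background}

\begin{remark} \label{R:valuations}
We use the following facts about valuations centered on a klt pair $(X,B)$;
see \cite[\S\S 4--6]{jm} and \cite{bdffu}.
\begin{enumerate}
\item[(a)]
Let $(W,D)$ be a log resolution, with $D$ reduced and containing the
exceptional divisors and the transform of $B$. Each $v$ retracts to a
valuation $r_W(v)$ monomial along $D$, and $A(v) = A(r_W(v)) + A_{W,D}(v)$.
As $(W,D)$ grows, $A(r_W(v))$ increases to $A(v)$, and $r_W(v)(f) = v(f)$
eventually for each $f$.
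\item[(b)]
For $a > 0$, the set $\{A \leq a\}$ (including the trivial valuation) is
compact for pointwise convergence.
\item[(c)]
For a graded sequence of nonzero ideals $\gotha_\bullet$, the function
$v(\gotha_\bullet) = \inf_k v(\gotha_k)/k$ is continuous on $\{A \leq a\}$.
By Dini's theorem, $v(\gotha_k)/k$ converges to it uniformly there as $k$
runs through the factorials. We have $\lct(\gotha_\bullet) = \lim
k\lct(\gotha_k) = \inf_v A(v)/v(\gotha_\bullet)$.
\item[(d)]
If this infimum is finite, it is attained by a quasi-monomial valuation
\cite[Theorem~1.1]{xu}.
\end{enumerate}
We write $\gotha_k(v) = \{f \in \calO_X: v(f) \geq k\}$. Thus
$w(\gotha_\bullet(v)) \geq \gamma$ means that $w \geq \gamma v$ on the
local ring at the center of $w$.
\end{remark}

\begin{remark} \label{R:mmp}
We also use the following results of birational geometry. Let $(X,B)$ be
klt.
\begin{enumerate}
\item[(a)]
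If $A_{X,B}(E) < 1$, there is a projective birational morphism $Y \to X$
such that $E$ lies on $Y$, $-E$ is relatively ample, and no other divisor
is exceptional. If $X$ is $\QQ$-factorial, so is $Y$. On a $\QQ$-factorial
variety of Fano type over a base, the minimal model program (MMP) for any
divisor can be run to completion \cite{bchm}.
\item[(b)]
(Tie-breaking \cite[Proposition~8.7.1]{kollar-tie}.) Let $G \geq 0$ be
$\QQ$-Cartier, with $(X,B+G)$ lc but not klt. Then some lc place $S$ of
this pair is the only lc place of an lc pair $(X,B+G_1)$ with $G_1 \geq 0$.
Extracting $S$ as in (a) gives a plt pair; we call this a \emph{plt
blowup}.
\item[(c)]
Let $Y \to X$ be birational and of Fano type, with $(Y,S)$ lc, $S$ reduced,
and $-(K_Y+S)$ relatively nef. Then over a neighborhood of any point of $X$
there is an lc pair $(Y,\Gamma)$ with $\Gamma \geq S$ and $I(K_Y+\Gamma)
\sim 0$, where $I$ depends only on $\dim X$ \cite[Theorem~1.8]{birkar1}.
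\item[(d)]
The projective varieties of given dimension underlying $\eps$-lc pairs with
$-(K+B)$ ample form a bounded family \cite[Theorem~1.1]{birkar2}.
\end{enumerate}
\end{remark}

\subsection{The value of an operator}

Restricting an operator to a divisor produces an operator on the normal
bundle. For this reason we allow some extra variables.

\begin{defn} \label{D:operator}
Let $K$ be a function field over $\CC$, and let $t = (t_1,\dots,t_j)$ be
\emph{auxiliary variables}, with $j \geq 0$. An \emph{operator over $K$} is
a nonzero differential operator $P$ on $K[t^{\pm 1}]$ which preserves the
grading by $\ZZ^j$. For a valuation $v$ of $K$, put $v(ft^k) = v(f)$, and
let $v(P)$ be the infimum of $v(Pz) - v(z)$ over nonzero homogeneous $z$.
This is upper semicontinuous in $v$, and is unchanged if the $t_i$ are
multiplied by elements of $K^\times$.

A family $P_1,\dots,P_j$ of operators without auxiliary variables is
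represented by $P = \sum_i P_i\, t_i\, \del/\del t_i$, for which $v(P) =
\min_i v(P_i)$.
\end{defn}

The next lemma is a variant of \cite[Lemma~1.5.2]{ked1}.

\begin{lemma} \label{L:gauss}
Let $x = (x_1,\dots,x_n)$ be a transcendence basis of $K$. Write an
operator of order at most $m$ as $P = \sum_\alpha a_\alpha \theta^\alpha$,
where the $\theta_i$ run through the $x_i\, \del/\del x_i$ and the $t_i\,
\del/\del t_i$. Put $v_x(P) = \min_\alpha v(a_\alpha)$.
\begin{enumerate}
\item[(a)]
$v_x(P)$ is the minimum of $v(Pz/z)$ over Laurent monomials $z$ in $x,t$.
Hence $v(P) \leq v_x(P)$.
\item[(b)]
If $v(\theta_i) \geq -\eps$ for all $i$, where $\eps \geq 0$, then
\[
v(P) \geq v_x(P) - m\eps, \qquad v_x(P^N) \leq N(v_x(P) + m\eps).
\]
If $\eps = 0$, then $v = v_x$ is additive on products of operators.
\end{enumerate}
\end{lemma}
\begin{proof}
If $z$ has exponent $k$, then $Pz/z = \sum a_\alpha k^\alpha$. As $v$ is
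trivial on $\QQ$, interpolation gives (a). The first inequality of (b) is
clear. For $\eps' > \eps$, the function $\min_\alpha (v(a_\alpha) -
\eps'|\alpha|)$ is additive on products, because commuting $\theta_i$ past
a coefficient creates only terms of larger value. Letting $\eps'$ decrease
to $\eps$ gives the rest.
\end{proof}

\begin{lemma} \label{L:approx}
Let $(X,B)$ be klt, and let $P$ be an operator over $\CC(X)$.
\begin{enumerate}
\item[(a)]
Let $(W,D)$ be a log resolution. Choose \'etale coordinates $x$ at the
center of $v$, consisting of equations for the components of $D$ through
that point together with units. Then $v(\theta_i) \geq -A_{W,D}(v)$.
\item[(b)]
On the monomial valuations of $(W,D)$, the function $v(P)$ is continuous
and piecewise linear with integral slopes.
\item[(c)]
If $v$ is nontrivial and $A(v) < \infty$, then $v(P)$ is finite. Moreover,
$v$ is the limit of a net of divisorial valuations $v'$, whose centers
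specialize to that of $v$, with $A(v') \to A(v)$ and $v'(P) \to v(P)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), we may assume by Remark~\ref{R:valuations}(a) that $v$ is monomial
on a higher model $(W',D')$. The logarithmic vector fields of $W'$ have
nonnegative value. The logarithmic Jacobian matrix of $W' \to W$ has
regular entries, and its determinant has value $A_{W,D}(v)$. Cramer's rule
gives (a). Lemma~\ref{L:gauss} then gives (b) and the finiteness in (c).

Now choose $W$ with $A_{W,D}(v) < \eps$. For $W'$ high enough, $v' =
r_{W'}(v)$ has $v'_x(P) = v_x(P)$, so $v'(P) \geq v(P) - m\eps$. Perturb
the weights of $v'$ to rational ones. Together with upper semicontinuity,
this proves (c).
\end{proof}

\subsection{Triples}

\begin{defn} \label{D:triple}
Let $P$ be an operator over $\CC(X)$ of order at most $m$. A \emph{triple}
$(X,B,L)$ for $P$ consists of a divisor $B = \sum_G (1 - 1/r_G)G$, with
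$r_G \in \ZZ_{>0} \cup \{\infty\}$, and a $\QQ$-divisor $L$. We require
$K_X+B$ and $L$ to be $\QQ$-Cartier, and impose the following at each prime
divisor $G$ of $X$.
\begin{enumerate}
\item[(a)]
Suppose $r = r_G$ is finite. Let $\calO'$ be obtained from $\calO_{X,G}$ by
adjoining an $r$-th root $s$ of a uniformizer. Then $l = rG(L)$ is an
integer, and $s^lP$ preserves $\calO'[t'^{\pm 1}]$, where $t'_i =
s^{e_i}t_i$ for some integers $e_i$. These integers are zero for all but
finitely many $G$.
\item[(b)]
Suppose $r_G = \infty$. Then $G(L)$ is an integer and $G(P) + G(L) \geq 0$.
\end{enumerate}
We put $\phi(v) = \phi_X(v) = v(P) + v(L)$. In case (a), we have $A(G) =
1/r$, $r\phi(G) \in \ZZ$, and $\phi(G) \geq -m/r$.
\end{defn}

\begin{defn} \label{D:transform}
Let $\pi: Y \to X$ be projective and birational. Let $\calE$ be a finite
set of prime divisors on $Y$ containing the exceptional ones. The
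\emph{transform} of $(X,B,L)$ along $\calE$ is given by
\[
K_Y + B_Y = \pi^*(K_X+B) + \sum_{E \in \calE} A(E)E, \qquad
L_Y = \pi^*L - \sum_{E \in \calE} \phi(E)E.
\]
Each $E \in \calE$ has coefficient $1$ in $B_Y$ and $-E(P)$ in $L_Y$. The
transform is therefore a triple whenever these divisors are $\QQ$-Cartier.
The same is true of the pushforward of a triple under a birational
contraction.
\end{defn}

\section{Adjunction and positivity}

In this section, we restrict triples to boundary divisors, and derive lower
bounds for $\phi$ from the theorem of Campana and P\u{a}un. All operators
have order at most $m$.

\subsection{Adjunction}

\begin{lemma} \label{L:adjunction}
Let $(Y,B,L)$ be a triple with $(Y,B)$ dlt. Let $E$ be a component of
$\lfloor B \rfloor$ with $\phi(E) = 0$. Then there are an operator $P_E$
over $\CC(E)$ of order at most $m$ and a triple $(E,B_E,L_E)$ for it, with
\[
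K_E + B_E = (K_Y+B)|_E, \qquad L_E \sim_\QQ L|_E.
\]
Given a divisor $F$ over $E$ and a $\QQ$-Cartier divisor $\Delta$ on $Y$
not containing $E$, there is a divisor $F'$ over $Y$ with
\[
A_{Y,B}(F') = A_{E,B_E}(F), \qquad \phi_Y(F') = \phi_E(F), \qquad
F'(\Delta) = F(\Delta|_E).
\]
\end{lemma}
\begin{proof}
Choose $\tau$ with $E(\tau) = 1$. The graded ring of $\CC(Y)$ for $E$ is
$\CC(E)[\overline{\tau}^{\pm 1}]$; we take $\overline{\tau}$ as a new
auxiliary variable. Let $P_E$ be the initial form of $\tau^{-E(P)}P$, and
put $L_E = (L + E(P)\divi \tau)|_E$.

Take a log resolution on which $F$ is a component of the intersection of
$E$ with a divisor $\tilde{F}$. Let $F'$ be the monomial valuation with
weight $a$ on $E$ and $1$ on $\tilde{F}$. For $a$ a large integer, the
three equalities hold, the second by Lemma~\ref{L:gauss}.

It remains to check Definition~\ref{D:triple} at a prime divisor $G$ of
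$E$. We work at the generic point of $G$ in $Y$. Suppose first that $(Y,B)$
is plt there. Let $Y'$ be the index one cover of $K_Y+B$, and let $E'$ be
the preimage of $E$. Then $(Y',E')$ is plt with $K_{Y'}+E'$ Cartier, so
$Y'$ and $E'$ are smooth at the points over $G$. The cover has ramification
index $r_H$ along each prime divisor $H \neq E$, and is unramified along
$E$. By the Hurwitz formula, $G$ has coefficient $1 - 1/r$ in $B_E$, where
$r$ is the ramification index of $E' \to E$.

The pullback of $L$ is integral, so it has a local equation $f$ on $Y'$.
Likewise, we can multiply the $t_i$ by functions on $Y'$ having the orders
$e_i$ of Definition~\ref{D:triple}(a), and order $0$ along $E'$. Write $fP$
in the resulting variables and in a frame logarithmic along $E'$. Its
coefficients are regular in codimension one, hence regular. Restricting to
$E'$ gives condition (a) at $G$, since multiplying auxiliary variables by
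units does not affect that condition.

Otherwise $Y$ is smooth at $G$, and $B$ consists there of two transverse
components with coefficient $1$. The same argument, with a frame
logarithmic along both, gives condition (b).
\end{proof}

\subsection{Positivity}

\begin{prop} \label{P:positivity}
Let $(X,B,L)$ be a triple, and let $X \to Z$ be projective. Let $\Delta
\geq 0$ be a $\QQ$-Cartier divisor such that $(X,B+\Delta)$ is lc and $K_X
+ B + \Delta \equiv_Z 0$. Let $\pi: W \to X$ be a log resolution, and let
$\calE$ be a finite set of prime divisors on $W$ containing the exceptional
ones. Then
\[
D = \pi^*(L + m\Delta) - \sum_{G \in \calE}
\bigl(\phi(G) + mG(\Delta)\bigr)G
\]
is pseudoeffective on the general fiber of $W$ over its image in $Z$.
\end{prop}
\begin{proof}
Let $\Theta$ have coefficient $1$ along $\calE$ and agree with $B+\Delta$
elsewhere. After further blowing up, we may assume that $\Theta$ has normal
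crossings. As $(X,B+\Delta)$ is lc, $K_W+\Theta$ is pseudoeffective on a
general fiber $V$.

Take a transcendence basis $(y,z)$, where $z$ is a transcendence basis for
the image of $X$ in $Z$. The principal symbol of $P$ is a polynomial in the
$\del_y$, $\del_z$ and $t\del_t$. Take the coefficient of a monomial in
$t\del_t$ of least degree occurring in it. In that coefficient, take the
coefficient of a monomial in $\del_z$ of greatest degree. The result is a
nonzero symmetric tensor $\sigma$ of some degree $p \leq m$, tangent to the
fibers. It is unaffected by changing $y$ or by multiplying the $t_i$ by
functions.

On a suitable finite cover of $V$, the orbifold cotangent bundle $\Omega$
of $(V,\Theta|_V)$ is generated, along a divisor $\{\tau = 0\}$ with
coefficient $b$, by $d\tau/\tau^b$ and the differentials of the other
coordinates. By Definition~\ref{D:triple}, $\sigma$ defines a nonzero map
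from $\Omega^{\otimes p}$ to the pullback of $\calO_V(D)$. Indeed, along $G
\in \calE$ the coefficient of $D$ is $-G(P)$; along any other $G$, the
divisor $\Delta$ adds a pole of order at most $pG(\Delta)$. By
\cite[Theorem~1.3]{cp}, pseudoeffectivity of $K_V + \Theta|_V$ implies that
every quotient of a tensor power of $\Omega$ has nonnegative degree on
every movable class of $V$. Hence $D|_V$ is pseudoeffective by \cite{bdpp}.
\end{proof}

\begin{cor} \label{C:lower bound}
Let $(X,B,L)$ be a triple, and let $\Delta \geq 0$ be $\QQ$-Cartier with
$(X,B+\Delta)$ lc. Then $\phi(F) + mF(\Delta) \geq 0$ for every lc place
$F$ of $(X,B+\Delta)$.
\end{cor}
\begin{proof}
If $F$ lies on $X$, this is part of Definition~\ref{D:triple}. Otherwise,
take a $\QQ$-factorial dlt modification $Y$ of $(X,B+\Delta)$ containing
$F$. Transform the triple along the exceptional divisors, and let
$\Delta_Y$ be the strict transform of $\Delta$. Then $L_Y + m\Delta_Y
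\equiv_X -\Psi$, where $\Psi = \sum (\phi(E) + mE(\Delta))E$ is
exceptional. By Lemma~\ref{L:adjunction} and
Proposition~\ref{P:positivity}, $-\Psi$ is pseudoeffective on the general
fiber of each exceptional $E$ over its image.

If the negative part $\Psi^-$ were nonzero, one of its components would be
covered by contracted curves $C$ with $\Psi^- \cdot C < 0$
\cite[Lemma~3.6.2]{bchm}. These would have $-\Psi \cdot C < 0$, a
contradiction.
\end{proof}

\section{Divisors computing the threshold}
\label{sec:extract}

In this section, we show that the threshold is computed by a divisor which
can be extracted by itself. The main step is
Proposition~\ref{P:compare}, which transfers a lower bound for $v(P)$ from
one valuation to another.

\subsection{Peak valuations}

We need a refinement of Berkovich's proof that the spectrum of a Banach
ring is nonempty \cite[Theorem~1.2.1]{berkovich}.

\begin{defn}
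Let $\calH$ be the monoid of nonzero homogeneous elements of a graded
domain. An \emph{order function} is a map $\mu: \calH \to [0,\infty]$ with
$\mu(1) = 0$ and
\[
\mu(xy) \geq \mu(x) + \mu(y), \qquad \mu(x^N) = N\mu(x), \qquad
\mu(x+y) \geq \min\{\mu(x),\mu(y)\},
\]
the last for $x,y$ of equal degree. We put $\mu(0) = \infty$. We call $\mu$
\emph{additive} if the first inequality is always an equality.
\end{defn}

\begin{lemma} \label{L:peak}
Let $\mu$ be an order function with finite values, and let $x_0 \in \calH$.
There is an additive order function $w \geq \mu$ with $w(x_0) = \mu(x_0)$
and the following property. For all $x \in \calH$, all real $\beta < w(x)$,
and all $\eps > 0$, there is $y \in \calH$ with
\begin{equation} \label{eq:peak}
\mu(y) > w(y) - \eps, \qquad \mu(xy) > \beta + w(y).
\end{equation}
\end{lemma}
\begin{proof}
Consider pairs $(w,\calY)$ of an order function $w \geq \mu$ and a
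submonoid $\calY \subseteq \calH$, subject to two conditions. First, for $y
\in \calY$ we have $w(y) < \infty$ and $w(xy) = w(x) + w(y)$ for all $x$.
Second, \eqref{eq:peak} can always be achieved with $y \in \calY$. One such
pair is $(\mu,\{1\})$. Declare $(w,\calY) \leq (w',\calY')$ if $w \leq w'$,
$\calY \subseteq \calY'$, and $w = w'$ on $\calY$. Every chain is bounded
by its supremum.

Given a pair and $z$ with $w(z) < \infty$, define $w'(x)$ as the increasing
limit of $w(xz^N) - Nw(z)$. Let $\calY'$ be generated by $\calY$ and $z$.
Then $w'$ is an order function which agrees with $w$ on $\calY'$ and
satisfies the first condition. To check the second, let $\beta < w'(x)$.
Choose $N$ with $w(xz^N) > \beta + Nw(z)$. Apply \eqref{eq:peak} for $w$ to
$xz^N$ and to $z^N$, with small enough errors, to obtain $y_1, y_2 \in
\calY$. Then $y = z^Ny_1y_2$ works for $w'$, since
\[
\mu(y) \geq \mu(z^Ny_2) + \mu(y_1), \qquad
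\mu(xy) \geq \mu(xz^Ny_1) + \mu(y_2).
\]
Apply this construction to $(\mu,\{1\})$ with $z = x_0$, and take a maximal
pair above the result. By maximality, every $z$ with $w(z) < \infty$ lies
in $\calY$. Hence $w$ is additive.
\end{proof}

\subsection{A comparison inequality}

\begin{prop} \label{P:compare}
Let $X$ be klt of dimension $n$, and let $P: \calO_X \to \calO_X$ be a
nonzero differential operator of order at most $m$. Let $E$ be the divisor
of a plt blowup $Y \to X$, and let $R$ be the local ring of $X$ at its
center $\eta$. Suppose that $E$ is an lc place of an lc pair $(X,\Delta)$,
where $\Delta = a\divi g$ with $g \in R$ and $a \in \QQ_{>0}$. Let $v$ be a
valuation with $A(v) < \infty$, and let $\gamma > 0$ satisfy $E \geq \gamma
v \geq 0$ on $R$. Then
\[
E(P) + mA(E) \geq \gamma\bigl(v(P) + m\,v(\Delta)\bigr).
\]
\end{prop}
\begin{proof}
Write $e$ for the left side. If $\dim R = 1$, then $v$ is a multiple of $E$
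and $e \geq 0$, so the claim is clear. Assume $\dim R > 1$.

\smallskip
\emph{Step 1: the graded ring.}
Replace $E$ by its generic fiber, a projective variety over the residue
field $\kappa$ of $R$. Let $\overline{R} \subset \CC(E)[t^{\pm 1}]$ be the
graded ring of $R$ for $E$, where $t$ is the initial form of some $\tau$
with $E(\tau) = 1$. Bars will denote initial forms. The $\QQ$-divisor $M =
(\divi \tau - E)|_E$ is ample. An element $x = ft^j$ of $\overline{R}$ has
the effective divisor $\divi x = \divi f + jM$, and $\overline{R}_j =
H^0(E,jM)$ for sufficiently divisible $j$.

Transform $(X,0,0)$ along $E$ and apply Lemma~\ref{L:adjunction}. We obtain
a triple $(E,B_E,L_E)$ with $(E,B_E)$ klt and $L_E = E(P)M$. Write $A_E$
for its log discrepancy. The divisor $\Delta_E = a \divi \overline{g}
\sim_\QQ A(E)M$ makes $(E,B_E+\Delta_E)$ lc with numerically trivial log
canonical class. For a valuation $u$ of $\CC(E)$ over $\kappa$, put
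$\psi(u) = \phi_E(u) + m\,u(\Delta_E)$.

For homogeneous $x \in \overline{R}$, put
\[
\lambda(x) = \sup\{v(f): f \in R,\ \overline{f} = x\}, \qquad
\mu(x) = \lim_{N \to \infty} \lambda(x^N)/N.
\]
Then $\mu$ is an order function, and $\lambda(x) \leq \mu(x) \leq
\deg(x)/\gamma$. Let $Q$ be a differential operator preserving $R$. If
$\overline{Q}(\overline{f}) \neq 0$, then it is the initial form of $Qf$.
Hence
\begin{equation} \label{eq:shift}
\lambda(\overline{Q}x) \geq \lambda(x) + v(Q).
\end{equation}

Choose derivations $\delta_1,\dots,\delta_n$ of $R$ whose initial forms are
a basis of $\Der \CC(E)(t)$; for instance, take multiples of a logarithmic
frame along $E$. Let $d_i = E(\delta_i)$. After renumbering, the
derivations $t^{-d_i}\overline{\delta}_i$ for $i < n$ restrict to a basis
$D_1,\dots,D_{n-1}$ of $\Der \CC(E)$. Let $\omega$ be the dual volume form,
and put $d = \sum_{i<n} d_i$. Fix a nonzero homogeneous $h \in
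\overline{R}$ such that $\overline{R}[1/h]$ is regular, the
$\overline{\delta}_i$ generate its derivations, and
\begin{equation} \label{eq:h}
\deg h \geq d, \qquad \divi h \geq dM - \divi \omega - B_E.
\end{equation}

\smallskip
\emph{Step 2: sections.}
We claim that there is $j_0 \geq 0$ such that, for every sufficiently
divisible $\ell > 0$, some nonzero $s_\ell \in \overline{R}_{\ell e + j_0}$
satisfies
\begin{equation} \label{eq:section}
u(\divi s_\ell) + A_E(u) \geq \ell\,\psi(u)
\end{equation}
for all valuations $u$ of $\CC(E)$ over $\kappa$ with $A_E(u) < \infty$.

By Lemma~\ref{L:approx}(c), it is enough to treat divisors. Each divisor
imposes a linear condition on a finite-dimensional space, so it is enough
to treat finitely many. We may omit divisors on $E$ with $\psi \leq 0$. Fix
a sufficiently divisible $j_1$ with $j_1M$ very ample. By
Proposition~\ref{P:positivity}, there is an effective $D \sim_\QQ (\ell e +
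j_1)M$ with $u(D) \geq \ell\psi(u)$ for the given divisors $u$. Take $j_0 =
(n+1)j_1$. By Nadel vanishing and Castelnuovo--Mumford regularity
\cite[\S 9.4]{lazarsfeld}, $(\ell e + j_0)M$ has a nonzero section lying in
the multiplier ideal of $D$ on $(E,B_E)$. This proves the claim.

Fix $\ell$, and let $w$ be given by Lemma~\ref{L:peak} for $\mu$ and $x_0 =
s_\ell h$. Thus
\begin{equation} \label{eq:upper}
w(s_\ell) + w(h) \leq (\ell e + j_0 + \deg h)/\gamma.
\end{equation}

\smallskip
\emph{Step 3: $w$ is finite.}
The homogeneous $x$ with $w(x) = \infty$ span a prime ideal $\gothp$ not
containing $h$. Take such an $x$, any real $\beta$, and $y$ as in
\eqref{eq:peak}. For $\delta = \delta_i$, we have
\[
\overline{\delta}^N((xy)^N) \equiv N!\,(y\,\overline{\delta}x)^N
\pmod{\gothp}.
\]
By \eqref{eq:shift}, $Nw(y\,\overline{\delta}x) \geq \lambda((xy)^N) +
Nv(\delta)$. Letting $N \to \infty$ gives $w(\overline{\delta}x) \geq \beta
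+ v(\delta)$. Since $v(\delta)$ is finite and $\beta$ is arbitrary,
$\gothp$ is stable under the $\overline{\delta}_i$. Hence $\gothp = 0$
\cite[Proposition~1.2.3]{ked1}.

Thus $w$ extends to a valuation of $\CC(E)(t)$, by taking the minimum over
homogeneous components. Its restriction $u$ to $\CC(E)$ is trivial on
$\kappa$. We have
\[
w(x) = u(\divi x) + b\deg x, \qquad b = w(t) - u(M).
\]
Taking $x$ of positive degree not vanishing at the center of $u$ shows that
$b \geq 0$.

\smallskip
\emph{Step 4: powers of operators.}
Let $Q$ preserve $R$ and have order at most $q$. We claim that for any
nonzero homogeneous $x_1,\dots,x_p \in \CC(E)[t^{\pm 1}]$,
\begin{equation} \label{eq:spectral}
\liminf_{N \to \infty} \frac{1}{N} \min_{k \in \ZZ^p}
w\bigl(\overline{Q}^N(x^k)/x^k\bigr) \geq v(Q).
\end{equation}
Fix $\eps > 0$. By \eqref{eq:peak}, the $x_i$ are Laurent monomials in
finitely many homogeneous $f_1,\dots,f_r \in \overline{R}$ with $\mu(f_i) >
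w(f_i) - \eps$. There is then a constant $C$ with $\lambda(f^k) \geq w(f^k)
- \eps|k| - C$ for all $k \in \ZZ_{\geq 0}^r$. If also $|k| \leq qN$, then
\eqref{eq:shift} gives
\[
w\bigl(\overline{Q}^N(f^k)/f^k\bigr) \geq N(v(Q) - q\eps) - C.
\]
Now $\overline{Q}^N(f^k)/f^k$ is a polynomial in $k$ of degree at most
$qN$. By interpolation, the same bound holds for all $k \in \ZZ^r$. This
proves \eqref{eq:spectral}.

\smallskip
\emph{Step 5: bounds for $A_E(u)$ and $w(\overline{P})$.}
The coefficient of $k^N$ in $\overline{\delta}_i^N(x^k)/x^k$ is
$(\overline{\delta}_ix/x)^N$. So \eqref{eq:spectral} gives
$w(\overline{\delta}_i) \geq v(\delta_i)$, whence $u(D_i) \geq v(\delta_i)
- d_iw(t)$. Let $W$ be a log resolution of $(E,B_E)$, with coordinates $y$
at the center of $u$ as in Lemma~\ref{L:approx}(a). Comparing $\omega$ with
$\bigwedge dy_j/y_j$ gives
\[
A_E(r_W(u)) = -u\bigl(\det(D_iy_j/y_j)\bigr) - u(\divi \omega + B_E).
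\]
Put $C_0 = -\sum_{i<n} v(\delta_i)$, which is independent of $\ell$. Using
\eqref{eq:h} and taking the supremum over $W$, we get
\begin{equation} \label{eq:discrepancy}
A_E(u) \leq C_0 + db + u(dM - \divi \omega - B_E) \leq C_0 + w(h).
\end{equation}
In particular $A_E(u)$ is finite. By Lemma~\ref{L:approx}(a), for each
$\eps > 0$ there is a transcendence basis $x$ of $\CC(E)(t)$, consisting of
$t$ and elements of $\CC(E)$, with $w(\theta_i) \geq -\eps$.
Lemma~\ref{L:gauss} and \eqref{eq:spectral} give
\[
v(P) \leq \liminf_{N \to \infty} w_x(\overline{P}^N)/N
\leq w_x(\overline{P}) + m\eps \leq w(\overline{P}) + 2m\eps.
\]
Hence $w(\overline{P}) \geq v(P)$.

\smallskip
\emph{Step 6: conclusion.}
We have $w(\overline{P}) = \phi_E(u) + bE(P)$ and $a\,w(\overline{g}) =
u(\Delta_E) + bA(E)$. Since $w(\overline{g}) \geq v(g)$, it follows that
$\psi(u) + be \geq v(P) + m\,v(\Delta)$. By \eqref{eq:section},
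\eqref{eq:discrepancy} and \eqref{eq:upper},
\[
\ell\bigl(v(P) + m\,v(\Delta)\bigr) \leq w(s_\ell) + A_E(u)
\leq C_0 + (\ell e + j_0 + \deg h)/\gamma.
\]
Divide by $\ell$ and let $\ell \to \infty$.
\end{proof}

\subsection{Existence and extraction}
\label{subsec:exist}

\begin{hypothesis} \label{H:family}
Throughout \S~\ref{subsec:exist}, let $X$ be klt, and let $L$ be an
integral $\QQ$-Cartier divisor. Let $P_1,\dots,P_j: \calO_X \to \calO_X(L)$
be nonzero differential operators of order at most $m$. Put $\phi(v) =
\min_i v(P_i) + v(L)$.
\end{hypothesis}

\begin{defn}
The \emph{threshold} $c = c(X,L)$ is the infimum of $A(F)/\phi(F)$ over
divisors $F$ over $X$ with $\phi(F) > 0$. The family is \emph{log
canonical} if $c = \infty$. The \emph{log canonical locus} consists of the
points lying in the closure of the center of no such $F$.

By Lemma~\ref{L:gauss}(a), $\phi$ is bounded above by the value of a fixed
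divisor, so $c > 0$. By Lemma~\ref{L:approx}(c), $\phi \leq A/c$ on all
valuations with $A < \infty$. If $c < \infty$, we call a nontrivial
valuation \emph{optimal} if $A = c\phi < \infty$.
\end{defn}

\begin{theorem} \label{T:extract}
Suppose $c < \infty$.
\begin{enumerate}
\item[(a)]
If $v$ is optimal, then $\lct(\gotha_\bullet(v)) = A(v)$.
\item[(b)]
The closure $V$ of the set of centers of optimal divisors is nonempty, and
each of its generic points is the center of an optimal divisor.
\end{enumerate}
\end{theorem}
\begin{proof}
We first explain how to assume locally that $L = 0$. Write $qL = \divi f$
on an affine open set. Each $f^{1/q}P_i$ is regular on the index one cover
of $L$, so $Q_i = (f^{1/q}P_i)^q$ preserves $\calO_X$. The operator
$f^{-z}P_if^z$ is a polynomial in $z$, and it has value $v(P_i)$ for $z \in
\ZZ$. By interpolation and symmetry, the same holds for $z \in \QQ$. Hence
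$v(Q_i) = q(v(P_i) + v(L))$, first for divisorial $v$ by
Lemma~\ref{L:gauss}, then whenever $A(v) < \infty$ by
Lemma~\ref{L:approx}(c). So we may replace the $P_i$ by the $Q_i$,
rescaling $\phi$, $c$ and $m$.

On affine $X$ with $L = 0$, we use the following construction. Given a
nonzero proper ideal $\gotha$, let $\Delta$ be $\lct(\gotha)$ times the
average of the divisors of many general elements of $\gotha$. Then
$(X,\Delta)$ is lc, and its lc places are the divisors computing
$\lct(\gotha)$. By Remark~\ref{R:mmp}(b), one of them gives a plt blowup,
to which Proposition~\ref{P:compare} applies.

For (a), normalize $\phi(v) = 1$, so that $A(v) = c$. Put $c_k =
k\lct(\gotha_k(v))$, with $k$ a factorial, and let $E$ and $\Delta$ be
constructed from $\gotha_k(v)$. Then $v(\Delta) \geq c_k$. By
Remark~\ref{R:valuations}(c), $E \geq \gamma v$ with $\gamma = (1/c_k -
\eps_k)A(E)$, where $\eps_k \to 0$. Proposition~\ref{P:compare}, applied to
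each $P_i$, gives
\[
\frac{1}{c} + m \geq \frac{\phi(E)}{A(E)} + m \geq
\Bigl(\frac{1}{c_k} - \eps_k\Bigr)(1 + mc_k).
\]
In the limit, $\lct(\gotha_\bullet(v)) \geq c$. The opposite inequality
follows by evaluating at $v$.

For (b), the set $\Sigma = \{A \leq c,\ \phi \geq 1\}$ of normalized
optimal valuations is nonempty and compact, by
Remark~\ref{R:valuations}(b) and semicontinuity. Let $\eta$ be a generic
point of the closure of the set of their centers. Choose a net in $\Sigma$
whose centers eventually lie in every neighborhood of $\eta$. A cluster
point is nonnegative on $R = \calO_{X,\eta}$, so its center is a
generization of $\eta$, hence equals $\eta$. It now suffices to find an
optimal divisor centered at $\eta$.

By compactness and Zorn's lemma, there is $v \in \Sigma$ centered at $\eta$
which is maximal for the pointwise order on $R$. By (a),
$\lct(\gotha_\bullet(v)) = c$ at $\eta$. By Remark~\ref{R:valuations}(d),
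there is a quasi-monomial $w$ centered at $\eta$ with $w \geq v$ and $A(w)
= c$. (Here we regard $\eta$ as a closed point over a purely transcendental
subfield of $R$, and pass to the algebraic closure of that subfield.) We
show that $v = w$.

Fix $q > 0$, and construct $E$ and $\Delta$ near $\eta$ from the ideal
$\gotha_k(v)^q\gotha_k(w)$. Let $\nu$ be the multiple of $E$ with $A(\nu) =
c$. Comparing $\nu$ with $w$ gives
\[
q\,\nu(\gotha_k(v)) + \nu(\gotha_k(w)) \geq (q+1)k.
\]
On the other hand, $\nu(\gotha_\bullet(w)) \leq \nu(\gotha_\bullet(v)) \leq
1$ by (a). By uniform convergence, both of these tend to $1$ as $k \to
\infty$, and $\liminf v(\Delta) \geq cq/(q+1)$.
Proposition~\ref{P:compare} then gives
\[
\liminf_{k \to \infty} \phi(\nu) \geq 1 - \frac{mc}{q+1}.
\]
Let $q \to \infty$, with $k$ growing fast enough. A cluster point of the
$\nu$ lies in $\Sigma$ and dominates $w \geq v$. By maximality, $v = w$.

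Thus $v$ is monomial on some log resolution, which we may choose so that
the weights of $v$ are linearly independent over $\QQ$. By
Lemma~\ref{L:approx}(b), $A - c\phi$ is linear near $v$. It is nonnegative
and vanishes at $v$, so it vanishes near $v$. Nearby rational weights give
an optimal divisor centered at $\eta$.
\end{proof}

\section{An ascending chain condition}
\label{sec:acc}

We now prove the ascending chain condition for a variant of the threshold,
in which only the lc places of a fixed complement are tested. This variant
is well suited to induction on the dimension.

\setcounter{theorem}{0}
\begin{hypothesis}
Throughout \S~\ref{sec:acc}, fix positive integers $m$ and $I$. All
operators have order at most $m$, with any number of auxiliary variables.
\end{hypothesis}

\subsection{Complemented triples}

\begin{defn}
A \emph{complemented triple} is a triple $(X,B,L)$ with $(X,B)$ klt,
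together with $\Gamma \geq B$ such that $(X,\Gamma)$ is lc and
$I(K_X+\Gamma)$ is Cartier. Let $\LC(\Gamma)$ be the set of lc places of
$(X,\Gamma)$. The \emph{threshold} $\ell \in (0,\infty]$ is the infimum of
$A(F)/\phi(F)$ over $F \in \LC(\Gamma)$ with $\phi(F) > 0$; here $A =
A_{X,B}$.

It is a \emph{Fano triple of index $c$} if it comes with a projective
morphism $X \to Z$, with general fibers of positive dimension, such that
$c > 0$, $L$ is ample over $Z$, and
\[
K_X + \Gamma \equiv_Z 0, \qquad K_X + B + cL \equiv_Z 0.
\]
\end{defn}

\begin{remark} \label{R:LC}
The set $\LC(\Gamma)$ indexes the rational rays of a finite cone complex,
on which $A$ and $\phi$ are rational piecewise linear. So a finite
threshold is rational and attained. Any divisor with $A(F) < 1/I$ belongs
to $\LC(\Gamma)$. By Corollary~\ref{C:lower bound} with $\Delta = \Gamma -
B$, we have $\phi \geq -mA$ on $\LC(\Gamma)$.

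For a Fano triple, take the Stein factorization and shrink $Z$; this does
not decrease $\ell$. We may and will assume that $Z$ is affine, that
$I(K_X+\Gamma) \sim 0$, and that all lc centers dominate $Z$. A model
extracting only members of $\LC(\Gamma)$ is of Fano type over $Z$, as one
sees by pulling back $K_X + \Gamma - \eps(\Gamma - B)$.
\end{remark}

\begin{lemma} \label{L:tie}
Consider a complemented triple, a rational $c > 0$, and a $\QQ$-Cartier
divisor $G \geq 0$. Suppose that $h(F) = A(F) - c\phi(F) - F(G)$ is
nonnegative on $\LC(\Gamma)$ and has a zero there. Then some zero $S \in
\LC(\Gamma)$ is the only lc place of an lc pair $(X,B+G_1)$ with $G_1 \geq
0$.
\end{lemma}
\begin{proof}
Extract a zero $S_0$ by $\pi: Y \to X$ with $-S_0$ ample, and transform the
triple along $S_0$. Put $G_Y = \pi^*G - S_0(G)S_0 \geq 0$. Then
\[
h(F) = A_{Y,B_Y}(F) - c\phi_Y(F) - F(G_Y).
\]
The pair $(Y,B_Y)$ is lc, and its lc places lie in $\LC(\Gamma)$. They have
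$\phi_Y \geq 0$ by Corollary~\ref{C:lower bound}, so they are all zeroes of
$h$. Since $-(K_Y+B_Y)$ is ample over $X$, they are exactly the lc places
of an lc pair $(X,B+G_0)$ with $G_0 \geq 0$. Now apply
Remark~\ref{R:mmp}(b).
\end{proof}

\subsection{Divisors through an lc place}

The next lemma uses the integrality of $F(P)$ for divisors $F$.

\begin{lemma} \label{L:through}
There is a constant $t_0$, depending only on $n$ and $I$, with the
following property. Consider a Fano triple of dimension at most $n$, with
index $c$ and threshold $\ell > c$. For each $F \in \LC(\Gamma)$, there is
an effective $G_0 \sim_\QQ -(K_X+B)$ with
\[
F(G_0) \geq \frac{1}{2t_0(m + 1/c)}.
\]
\end{lemma}
\begin{proof}
Blow up strata of a log resolution of $(X,\Gamma)$ until $F$ appears and
$\phi$ is linear on each cone of lc places. Then contract the exceptional
divisors outside $\LC(\Gamma)$ by an MMP over $X$. This gives a
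$\QQ$-factorial dlt modification $\pi: (Y,\Gamma_Y) \to (X,\Gamma)$ with
the same two properties. Transform the triple along the components $E$ of
$\lfloor \Gamma_Y \rfloor$. Put $\Delta_Y = \Gamma_Y - B_Y$ and
\[
N = L_Y + m\Delta_Y = \pi^*(L + m(\Gamma - B))
- \sum_E (\phi(E) + mA(E))E.
\]
We record three properties of $N$.

First, $I!\,N$ is integral, because components of $B$ with $r_G > I$ lie in
$\lfloor \Gamma \rfloor$.

Second, $G(P) + G(N) = 0$ for all $G \in \LC(\Gamma)$. Indeed, $\phi_Y(G) =
0$ by linearity, and $\Delta_Y$ contains no lc center.

Third, $N$ is big over $Z$. Indeed, $L \equiv (\Gamma-B)/c$ and
$\pi^*(\Gamma - B) = \Delta_Y + \sum A(E)E$, so
\[
N \equiv (m + 1/c)\Delta_Y + \sum_E (A(E)/c - \phi(E))E.
\]
Since $\ell > c$, the right side is effective, with the same support as the
big divisor $\pi^*(\Gamma-B)$.

Suppose that $t > 0$ is rational and $K_Y + tN$ is not pseudoeffective over
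$Z$. An MMP for this divisor ends with a Mori fiber space $Y' \to Z'$; we
mark pushforwards by primes. For $G \in \LC(\Gamma)$, the negativity lemma
gives
\[
A_{Y',0}(G) - t\bigl(G(P) + G(N')\bigr) \geq
A_{Y,0}(G) - t\bigl(G(P) + G(N)\bigr) \geq 1,
\]
where the last step holds because $Y$ is smooth at the center of $G$. By
Corollary~\ref{C:lower bound} on $Y'$, we have $G(P) + G(N') \geq 0$. Hence
$A_{Y',0}(G) \geq 1$. Every other divisor has log discrepancy at least
$1/I$ for $(Y',\Gamma')$. So $Y'$ is $(1/I)$-lc.

As $N'$ is big, it is ample over $Z'$. A general fiber $V$ is therefore a
$(1/I)$-lc Fano variety, of some dimension $d$. By Remark~\ref{R:mmp}(d),
it has a very ample divisor $H$ with $-K_V \cdot H^{d-1}$ bounded. Since
$N' \cdot H^{d-1} \geq 1/I!$, this bounds $t$.

Hence $K_Y + t_0N$ is pseudoeffective for a uniform $t_0$. Now $K_Y
\sim_\QQ -\Gamma_Y \leq -F$, and $N \leq \pi^*(L + m(\Gamma-B))$ by
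Remark~\ref{R:LC}. So $-t_0(m+1/c)\pi^*(K_X+B) - F$ is pseudoeffective over
$Z$. Doubling the first term makes it big, which proves the claim.
\end{proof}

\subsection{The induction}

\begin{theorem} \label{T:acc}
The following hold for every $n$.
\begin{enumerate}
\item[(A$_n$)]
The finite thresholds of complemented triples of dimension at most $n$
contain no infinite strictly increasing sequence.
\item[(B$_n$)]
Let $c_\infty \in (0,\infty]$. There is no sequence of Fano triples of
dimension at most $n$ whose indices $c_i$ and thresholds $\ell_i$ satisfy
$c_i < c_\infty$, $c_i \to c_\infty$, and $\liminf \ell_i \geq c_\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
Statement (B$_0$) is empty. Assume (B$_{n-1}$).

To prove (A$_n$), take a complemented triple with threshold $\ell <
\infty$. Let $S$ be given by Lemma~\ref{L:tie} with $c = \ell$ and $G = 0$.
If $S$ lies on $X$, then $1/\ell$ is an integer by
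Definition~\ref{D:triple}. Otherwise, take the plt blowup $Y$ of $S$ and
transform the triple. Then $L_Y$ is ample over $X$, and $K_Y + B_Y + \ell
L_Y \equiv_X 0$. By Lemma~\ref{L:adjunction}, adjunction to $S$ gives a
Fano triple of smaller dimension, with index $\ell$ and threshold at least
$\ell$. So a strictly increasing sequence of thresholds would contradict
(B$_{n-1}$).

Now suppose given a sequence violating (B$_n$). By (A$_n$), we may assume
that $\ell_i \geq c_\infty$ for all $i$. We drop the index $i$ where
possible.

Suppose first that infinitely many of the general fibers $(V,B|_V)$ are
$\eps$-lc for one $\eps > 0$. Then $B|_V$ and $L|_V$ have bounded
denominators. By Remark~\ref{R:mmp}(d), there is a very ample $H$ on $V$
such that, with $d = \dim V$, the numerator of
\[
c = \frac{-(K_V + B|_V) \cdot H^{d-1}}{L|_V \cdot H^{d-1}}
\]
takes finitely many values. The denominator is a positive integer divided
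by a fixed integer. Such numbers cannot approach $c_\infty$ from below.

We may therefore assume that there are $F_i \in \LC(\Gamma_i)$ with $A(F_i)
\to 0$. Let $G_0$ be given by Lemma~\ref{L:through}; then $F_i(G_0)$ is
bounded away from $0$. Fix a rational $c' \in (0,c_\infty)$. Let $\delta$
be the largest number such that $A(F) - c'\phi(F) - \delta F(G_0) \geq 0$
on $\LC(\Gamma)$. By Remark~\ref{R:LC}, it is rational, and
\[
0 < \delta \leq (1 + mc')A(F_i)/F_i(G_0) \to 0.
\]
Fix $i$ so large that $\delta + c'/c < 1$. Then $-(K_X + B + c'L + \delta
G_0)$ is ample over $Z$. Apply Lemma~\ref{L:tie} to $c'$ and $\delta G_0$,
obtaining $S$ and $G_1$. For small rational $\beta > 0$, put
\[
c'' = (1-\beta)c', \qquad G = (1-\beta)\delta G_0 + \beta G_1 + G_2,
\]
where $G_2$ is a general ample $\QQ$-divisor chosen so that $K_X + B + c''L
+ G \equiv_Z 0$. The function $h(F) = A(F) - c''\phi(F) - F(G)$ is
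nonnegative on $\LC(\Gamma)$, and $S$ is its only zero there.

Let $Y$ be a $\QQ$-factorial model containing $S$ and extracting nothing
else. Transform the triple along $S$. As $S$ dominates $Z$, an MMP for $-S$
over $Z$ ends with a Mori fiber space $Y' \to Z'$ on which $S$ is
relatively ample. Let $(Y',B',L')$ be the resulting triple, and let $G'$ be
the transform of $G$ with any multiple of $S$ removed. Over $Z$, we have
\begin{equation} \label{eq:two relations}
K_{Y'} + B' + c''L' + G' \equiv 0, \qquad
K_{Y'} + B' + cL' \equiv (A(S) - c\phi(S))S.
\end{equation}
The last coefficient is positive because $\ell > c$.

The first divisor in \eqref{eq:two relations} is crepant to $K_X + B + c''L
+ G$. Therefore
\[
h(F) = A_{Y',B'}(F) - c''\phi_{Y'}(F) - F(G').
\]
This has two consequences. First, $A_{Y',B'} \geq c''\phi_{Y'}$ on
$\LC(\Gamma)$. Second, by Corollary~\ref{C:lower bound}, every lc place of
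$(Y',B')$ is a zero of $h$; so $(Y',B')$ is plt.

Over $Z'$, the effective divisor $G'$ is nef. By \eqref{eq:two relations},
$L'$ is ample over $Z'$, and $K_{Y'} + B' + c^\sharp L' \equiv_{Z'} 0$ for
some $c^\sharp \in [c'',c)$. If the fibers of $Y' \to Z'$ have dimension at
least $2$, adjunction to $S$ gives a Fano triple of dimension less than
$n$, with index $c^\sharp$ and threshold at least $c''$.

Otherwise a general fiber is a rational curve on which $K_{Y'}+B'$ has
negative degree. It meets $S$ once, and it meets the rest of $B'$ in at
most one point, with coefficient $1 - 1/r$ say. On this curve,
$-(K_{Y'}+B')$ has degree $1/r$ and $rL'$ has integral degree. So
$1/c^\sharp$ is an integer.

Finally, let $c' \to c_\infty$ and $\beta \to 0$. The numbers $c^\sharp$
approach $c_\infty$ from below, so eventually they are not reciprocals of
integers. We obtain a sequence contradicting (B$_{n-1}$).
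\end{proof}

\section{Log canonical models}

We now combine \S~\ref{sec:extract} and \S~\ref{sec:acc}. We retain
Hypothesis~\ref{H:family}, and assume in addition that $X$ is
$\QQ$-factorial. Note that for any finite family of operators with rational
coefficients on a smooth $X$, a suitable $L$ exists.

\subsection{The main theorems}

\begin{lemma} \label{L:step}
Suppose $c(X,L) < \infty$, and let $S$ be an optimal divisor. There is a
projective birational morphism $\pi: Y \to X$, with $Y$ $\QQ$-factorial and
klt, such that $S$ lies on $Y$, $-S$ is $\pi$-ample, no other divisor is
exceptional, and $(Y,S)$ is lc.
\end{lemma}
\begin{proof}
By Theorem~\ref{T:extract}(a), $\lct(\gotha_\bullet(S)) = A(S)$. For $k$
large, general sections of an ample twist of $\gotha_k(S)$ thus give a klt
pair $(X,\Delta)$ with $A_{X,\Delta}(S) < 1$. Remark~\ref{R:mmp}(a) gives
$Y$; it is $X$ itself if $S$ lies on $X$. Since $-S$ is ample,
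$v(\gotha_\bullet(S)) = v(S)$ for all $v$. So $A_{Y,S}(v) = A(v) - A(S)v(S)
\geq 0$.
\end{proof}

\begin{theorem} \label{T:acc final}
For fixed $m$ and $n = \dim X$, the finite thresholds $c(X,L)$ are rational
and satisfy the ascending chain condition. In particular, there is a
constant $c_0(n,m)$ such that $c(X,L) > c_0(n,m)$ implies that the family
is log canonical.
\end{theorem}
\begin{proof}
Take an optimal divisor $S$ and the model $Y$ of Lemma~\ref{L:step}. Apply
Remark~\ref{R:mmp}(c) over the center of $S$, and push forward. Near that
center, we get an lc pair $(X,\Gamma)$ with $I(K_X+\Gamma)$ Cartier and $S
\in \LC(\Gamma)$, where $I$ depends only on $n$. By
Definition~\ref{D:operator}, $c(X,L)$ is then the threshold of a
complemented triple for an operator of order at most $m+1$. Apply
Theorem~\ref{T:acc}.
\end{proof}

\begin{theorem} \label{T:main}
Let $X$ be a $\QQ$-factorial klt quasi-projective complex variety, for
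instance a smooth one. Let $L$ be an integral divisor, and let
$P_1,\dots,P_j: \calO_X \to \calO_X(L)$ be nonzero linear differential
operators of any order. Then the log canonical locus $U \subseteq X$ is
open. There are a projective birational morphism $\pi: Y \to X$ and prime
divisors $S_1,\dots,S_r$ on $Y$, including all exceptional ones, with the
following properties.
\begin{enumerate}
\item[(a)]
$Y$ is $\QQ$-factorial and klt, $\pi$ is an isomorphism over $U$, and the
$S_i$ lie over $X \setminus U$.
\item[(b)]
The operators carry $\calO_Y$ into $\calO_Y(L_Y)$, where $L_Y = \pi^*L -
\sum_i \phi(S_i)S_i$.
\item[(c)]
The family is log canonical on $(Y,L_Y)$. That is, for every divisor $F$
over $Y$,
\[
\min_i F(P_i) + F(L_Y) \leq 0.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose $c = c(X,L)$ is finite, and let $V$ be as in
Theorem~\ref{T:extract}(b). Choose an optimal divisor $S$ centered at the
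generic point of a component $V_1$ of $V$. Let $\pi_1: X_1 \to X$ be given
by Lemma~\ref{L:step}, and put $L_1 = \pi_1^*L - \phi(S)S$. This is an
integral divisor, and $(X_1,L_1)$ again satisfies our hypotheses. For every
divisor $F$, we have
\[
A_{X_1}(F) - c\,\phi_{X_1}(F) = A_X(F) - c\,\phi_X(F) + F(S).
\]
So $c(X_1,L_1) \geq c$.

Suppose that equality holds. The optimal divisors over $X_1$ are then the
optimal divisors over $X$ with $F(S) = 0$. As $-S$ is ample, we have
$\pi_1^{-1}(V_1) = S$, and $\pi_1$ is an isomorphism away from $V_1$. So
the new set $V$ is the strict transform of the other components of the old
one, and it has fewer components.

Repeating the construction, we see that the threshold never decreases, and
stays constant only for finitely many consecutive steps. By
Theorem~\ref{T:acc final}, it becomes infinite after finitely many steps.
This gives $Y$, satisfying (b) and (c).

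By induction, each $S_i$ lies over $X \setminus U$. Away from the images of
the $S_i$, nothing has changed, so the family is log canonical there. Hence
$U$ is the complement of those images, which gives (a) and the openness of
$U$.
\end{proof}

\begin{example}
Let $P = \hbar^2\del_x^2 - x$ on the $(x,\hbar)$-plane, with $L = 0$. For
any divisor $F$, Lemma~\ref{L:gauss} gives
\[
\phi(F) \leq \min\{2F(\hbar) - 2F(x), F(x)\},
\]
while $A(F) \geq F(x) + F(\hbar)$; both are equalities for monomial $F$. So
$c = 5/2$, computed by the weights $(2,3)$. The substitution $x = s^2z$,
$\hbar = s^3$ turns $s^{-2}P$ into the Airy operator $\del_z^2 - z$, and
the process stops after this one step.
\end{example}

\subsection{Consequences}

\begin{cor}
In Theorem~\ref{T:main}, let $y$ be a smooth closed point of $Y$, and let
$f$ be a local equation of $L_Y$. For any formal coordinates
$x_1,\dots,x_n$ at $y$ and any weights $w_1,\dots,w_n \geq 0$, some $fP_i$
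contains a monomial $x^\alpha \del^\beta$ with $w \cdot (\alpha - \beta)
\leq 0$.
\end{cor}
\begin{proof}
Suppose not. By Dickson's lemma, only finitely many monomials matter, so we
may take the weights positive and rational. Replacing the coordinates by
algebraic approximations does not change the monomial valuation they
define. This valuation is divisorial and has $\phi_Y > 0$, a contradiction.
\end{proof}

For vector fields, the singularities of $Y$ can be removed. In dimension
three, this recovers the existence statement of \cite{mp} in the algebraic
case.

\begin{cor} \label{C:vector fields}
Every foliation by curves on a complex quasi-projective variety has a
proper birational model on a smooth Deligne--Mumford stack, on which a
local generator has non-nilpotent linear part at each of its zeroes.
\end{cor}
\begin{proof}
Resolve the variety, and apply Theorem~\ref{T:main} to a rational vector
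field $P$ defining the foliation. Pass to the stack over $Y$ whose charts
are the index one covers of $L_Y$. On such a chart, $fP$ is a regular
vector field, where $f$ is an equation of $L_Y$. It has value at most $0$
at every divisor, since logarithmic frames along a divisor remain such on a
finite cover. Regular vector fields lift to the functorial resolution of
singularities \cite[Corollary~4.7]{gkk}, which applies to the stack.
Dividing by the divisorial zeroes only lowers the values. The resulting
generators are log canonical, which is equivalent to non-nilpotence
\cite[Fact~I.ii.4]{mp}.
\end{proof}

\begin{remark}
The preceding proof does not extend to higher order, because a regular
operator of order two need not lift to a resolution. For a flat connection,
the criterion of \cite[Theorem~4.4.2]{ked1} asks that the irregularity be
linear in the valuation. For an operator of positive order, the norm grows
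along a general blowup, so one can ask only for the inequality in
Theorem~\ref{T:main}(c). We do not know whether that inequality can always
be achieved on a smooth orbifold.
\end{remark}

\end{document}
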